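```latex
\document{}
```
\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\newtheorem{quest}[lemma]{Question}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ro}{\mathring{r}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}

\title[The Farey tree and $L^2$ curvature]{The Farey tree and the $L^2$ curvature of simply-connected 4-manifolds}
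\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the infima of the $L^2$-norms of the Riemann and Ricci curvatures on all the manifolds $j\CP\#k\CPb$ and $nK3\#m(S^2\times S^2)$. For these manifolds, this settles Berger's existence problem for optimal metrics whenever the strict Hitchin--Thorpe inequality fails, and shows that optimal metrics are Einstein whenever it holds. Our metrics are assembled from Ricci-flat rational homology balls and Milnor fibres, which are put in position by handle slides along the 2-Farey tree of Golla and Owens.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

How little curvature can a closed smooth 4-manifold $M$ carry? Berger~\cite[Chapter~11]{Berger} made this precise by asking for the value of the first of the two scale-invariant quantities
\[
\I_\Rm(M)=\inf_g\int_M|\Rm|^2\,d\mu_g,\qquad \I_r(M)=\inf_g\int_M|r|^2\,d\mu_g,
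\]
and whether it is attained. Here $\Rm$ and $r$ are the Riemann and Ricci tensors of $g$. A metric attaining $\I_\Rm(M)$ is called \emph{optimal}.

We study these questions for the \emph{standard} simply-connected 4-manifolds, by which we mean
\[
j\CP\#k\CPb\qquad\text{and}\qquad nK3\#m(S^2\times S^2),\qquad j,k,m,n\ge0,
\]
with either orientation. By the work of Freedman and Donaldson, every closed simply-connected smooth 4-manifold that is non-spin, or that satisfies the $11/8$ inequality, is homeomorphic to one of these.

Both invariants are bounded below in terms of the Euler characteristic $\chi$ and the signature $\tau$. In particular, $\I_r(M)$ can only vanish if the Hitchin--Thorpe inequality $2\chi\ge3|\tau|$ holds~\cite{Hitchin,Thorpe}. Our main result is a strong converse. We call a metric \emph{locally hyperk\"ahler} if it is Ricci-flat and, near each point, one of the two halves $W^\pm$ of its Weyl tensor vanishes. Both signs are allowed.

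\begin{mainthm}\label{thm:main}
A standard $4$-manifold $M$ satisfies $2\chi(M)\ge3|\tau(M)|$ if and only if, for every $\eps>0$, there are a metric $g$ on $M$ and an open set $U\subset M$ such that $g$ is locally hyperk\"ahler on $U$ and
\[
\int_{M\setminus U}|\Rm|^2\,d\mu_g<\eps.
\]
\end{mainthm}

This determines both invariants, on either side of the Hitchin--Thorpe line.

\begin{maincor}\label{cor:values}
For every standard $4$-manifold $M$,
\[
\I_r(M)=8\pi^2\max\{0,\,3|\tau|-2\chi\}\qquad\text{and}\qquad
\I_\Rm(M)=8\pi^2\max\{\chi,\,3|\tau|-\chi\}.
\]
\end{maincor}

For optimal metrics, we obtain the following.

\begin{maincor}\label{cor:optimal}
Let $M$ be a standard $4$-manifold.
\begin{itemize}
\item[(i)] If $2\chi>3|\tau|$, then a metric on $M$ is optimal if and only if it is Einstein.
\item[(ii)] If $2\chi\le3|\tau|$, then $M$ admits an optimal metric if and only if, up to orientation, it is $K3$, or $k\CPb$ with $k\ge5$, or $\CP\#k\CPb$ with $k\ge10$.
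\end{itemize}
\end{maincor}

We do not decide which of the manifolds in (i) carry Einstein metrics. Note also that the smooth structure matters. The quintic surface has $\I_r=40\pi^2$ by~\cite{LeBrunRicci}, while the homeomorphic manifold $9\CP\#44\CPb$ has $\I_r=0$ by Corollary~\ref{cor:values}.

The proof of Theorem~\ref{thm:main} reduces to the cases of $K3$ and of $k\CPb$ with $0\le k\le4$. For the latter we use the method of Golla and Owens~\cite{GO}, which builds on the horizontal decompositions of Lisca and Parma~\cite{HD1,HD2}. They attach 2-handles to $S^1\times B^3$ along curves on nested tori and slide them over one another. This produces three disjoint rational homology balls in $\CPb$ for each node of a version of the Farey tree. We observe that the complement of these balls is the exterior of the singular points of a weighted projective plane, whose $L^2$ curvature tends to zero along a suitable sequence of nodes. The balls themselves can be filled with locally hyperk\"ahler metrics. Similar slides deal with $k=2,3,4$.

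\subsection*{History and motivation}
The closest earlier work is LeBrun's~\cite{LeBrunOptimal}. Einstein metrics are optimal, and so are scalar-flat anti-self-dual metrics. This gives $\I_\Rm$ for $S^4$, for $K3$, and for the del Pezzo surfaces (see~\cite{CLW}); see also the recent construction by Chu and Stern~\cite{CS} of Einstein metrics on connected sums of copies of $S^2\times S^2$. The simply-connected manifolds with scalar-flat anti-self-dual metrics were determined up to homeomorphism by LeBrun and Maskit~\cite{LM}, following work of several authors, including Rollin and Singer~\cite{RS}. The existence half of Corollary~\ref{cor:optimal}(ii) is theirs.

LeBrun also constructed minimising sequences on $4\CPb$ and $\CP\#9\CPb$, by resolving collapsed orbifolds. He showed that these two manifolds have no optimal metrics, and that neither does $j\CP\#k\CPb$ for $j\ge2$ and $k\ge9j$. Corollary~\ref{cor:optimal} replaces $9j$ by the Hitchin--Thorpe value $5j+4$. As far as we know, $\I_\Rm$ and $\I_r$ had been computed only in special cases in the remaining range $j\le k<9j$.

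Our analytic tools are familiar ones. Collapse with bounded curvature is due to Cheeger and Gromov~\cite{CG}, and Anderson~\cite{Anderson} performed surgery on short circles while keeping the Ricci curvature small. Approximately Einstein metrics obtained by resolving orbifold points are studied, for instance, by Ozuch~\cite{Ozuch}, and with bubbles of both orientations by Brendle and Kapouleas~\cite{BK}.

\subsection*{Notation and conventions}
We write $s$ for the scalar curvature and $\ro$ for the trace-free Ricci tensor, and we omit volume forms. As in~\cite{LeBrunOptimal}, norms are chosen so that
\[
|\Rm|^2=\tfrac1{24}s^2+\tfrac12|\ro|^2+|W^+|^2+|W^-|^2 .
\]
In particular $|r|^2=|\ro|^2+s^2/4\le6|\Rm|^2$. The Gauss--Bonnet and signature formulas give
\begin{align}
\int_M|\Rm|^2&=8\pi^2\chi+\int_M|\ro|^2,\label{eq:GB}\\
\int_M|\ro|^2&=-8\pi^2(2\chi+3\tau)+\int_M\Bigl(\frac{s^2}{12}+4|W^+|^2\Bigr).\label{eq:HT}
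\end{align}
All these integrals are unchanged when the metric is rescaled. We denote by $S^1_\eps$ the circle of length $2\pi\eps$, and by $B^3$ and $D^2$ the Euclidean unit balls. Orbifolds have finitely many singular points, and the \emph{exterior} of an orbifold is the complement of small open cones around them. We count $S^3$ as a lens space. Lens spaces, orbifolds and the pieces glued into them are considered up to unoriented diffeomorphism.

\subsection*{Organisation of the paper}
Section~\ref{s:slides} contains the Kirby calculus. In Section~\ref{s:balls} we put metrics on the resulting pieces, and in Section~\ref{s:blocks} we assemble them into metrics on $k\CPb$ for $k\le4$. In Section~\ref{s:sums} we take sums and prove the results stated above.

\section{Handle slides and the 2-Farey tree}\label{s:slides}

We follow the conventions of~\cite{GO}. View $B^3$ inside $\C\times\R$, with height function $t$. The regular level sets of $t$ in $\de(S^1\times B^3)$ are nested tori. In a Kirby diagram they surround the dotted circle, and they approach it as $t$ increases.

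For a primitive vector $u=(p,q)\in\Z^2$, let $K_u$ be the curve on one of these tori that is homologous to $p$ meridians and $-q$ Seifert longitudes of the dotted circle. We give it the framing $-pq-1$, which is $-1$ relative to the torus. If $u=(p,q)=2w$ with $w$ primitive, let $K_u$ be the $(2,-1)$-cable of $K_w$ with respect to the torus framing, again with framing $-pq-1$. The curves are unoriented, so $K_{-u}=K_u$.

Let $X(u_1,\dots,u_n)$ be obtained from $S^1\times B^3$ by attaching 2-handles along $K_{u_1},\dots,K_{u_n}$, placed at increasing heights. If its boundary is $S^1\times S^2$, we cap it off with $S^1\times B^3$ and call the result $\widehat X(u_1,\dots,u_n)$. By~\cite{LP}, this does not depend on the gluing map. We write $u^{[d]}$ for $d$ consecutive copies of $u$. For $p\ge1$, the manifold $X((p,q))$ is the rational homology ball $B_{p,q}$.

Set $\langle(p,q),(p',q')\rangle=pq'-p'q$. For primitive $u$ and $v$, sliding $K_v$ across the torus containing $K_u$ gives a diffeomorphism
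\begin{equation}\label{eq:slide}
X(\dots,u,v,\dots)\cong X(\dots,v-\langle u,v\rangle u,\,u,\dots).
\end{equation}
This is the Hurwitz move of~\cite[Proposition~4.6]{HD1}. We write $\sim$ for the equivalence relation on sequences generated by this move and by changes of sign. Throughout this section, $a=(1,0)$ and $b=(0,1)$.

\begin{lemma}\label{lem:base}
For $i,j\ge0$, the boundary of $X(b^{[i]},a,b,b,a,b^{[j]})$ is $S^1\times S^2$, and capping it off gives $(2+i+j)\CPb$.
\end{lemma}

\begin{proof}
The first $i$ and the last $j$ curves bound disjoint meridian discs in the solid tori at the two ends of $S^1\times S^2$. They are therefore split $(-1)$-framed unknots, and we blow them down.

Each of the other two copies of $K_b$ is a $(-1)$-framed unknot, bounding a disc that meets the first copy of $K_a$ once and misses the rest of the diagram. Blowing down both leaves the dotted circle with two unlinked meridians, framed $+1$ and $-1$. Cancelling one of them against the 1-handle turns the other into a $0$-framed unknot. The resulting manifold is $S^2\times D^2$, which caps off to $S^4$.
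\end{proof}

A \emph{2-Farey triple} is a triple obtained from $((1,0),(1,2),(0,2))$ by repeatedly applying the left and right moves
\[
(u_1,u_2,u_3)\mapsto(u_1,u_1+u_2,u_2),\qquad (u_1,u_2,u_3)\mapsto(u_2,u_2+u_3,u_3).
\]
By induction, such a triple satisfies
\begin{equation}\label{eq:farey}
u_2=u_1+u_3,\qquad\langle u_1,u_2\rangle=\langle u_2,u_3\rangle=2.
\end{equation}
Two of its entries are primitive, and the third is twice a primitive vector. The 2-Farey tree of~\cite{GO} consists of the triple reached by two left moves and all of its descendants. Applying $n\ge2$ left moves and then one right move gives the node
\begin{equation}\label{eq:branch}
\bigl((n+1,2),\ (2n+1,4),\ (n,2)\bigr).
\end{equation}

\begin{prop}\label{prop:slides}
In each of the following cases, $X$ has boundary $S^1\times S^2$ and $\widehat X$ is as stated.
\begin{itemize}
\item[(i)] For each node $(u_1,u_2,u_3)$ of the $2$-Farey tree, $\widehat X(u_1,u_2,u_3)\cong\CPb$.
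\item[(ii)] If the entry $2w$ of a $2$-Farey triple is replaced by $w^{[4]}$, then $\widehat X\cong4\CPb$.
\item[(iii)] $\widehat X((1,0)^{[2]},(1,1)^{[2]})\cong2\CPb$ and $\widehat X((1,0)^{[4]},(2,1))\cong3\CPb$.
\end{itemize}
\end{prop}

\begin{proof}
Part (i) is~\cite[Proposition~4.2]{GO}.

We prove (ii) by induction on the moves, as in the proof of that result. First, \eqref{eq:slide} remains valid when one of $u,v$ equals $2w$ and stands for $w^{[4]}$. If $u=2w$, then sliding $v$ across four copies of $w$ turns it into $v-4\langle w,v\rangle w=v-\langle u,v\rangle u$. If $v=2w$, then each copy of $w$ turns into $w-\langle u,w\rangle u$, which is half of $v-\langle u,v\rangle u$. So \eqref{eq:slide} and its inverse give
\[
(u_1,u_3-2u_2,u_2)\sim(u_1,u_2,u_3)\sim(u_2,u_1-2u_2,u_3).
\]
By \eqref{eq:farey}, $u_3-2u_2=-(u_1+u_2)$ and $u_1-2u_2=-(u_2+u_3)$. Thus the left and right moves preserve the diffeomorphism type. For the initial triple, we have $(b,b,a)\sim(b,a+b,b)\sim(a+2b,b,b)$. Hence
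\[
(a,a+2b,b^{[4]})\sim(a,b,b,a,b,b),
\]
and Lemma~\ref{lem:base} applies.

For (iii), note that $(a,b+ka)\sim(b+(k-1)a,a)$ for every $k$. This gives
\[
(a,a,a+b,a+b)\sim(a,b,b,a).
\]
It also gives $(a,b,a)\sim(a,a+b,b)\sim(b,a,b)$, and so
\[
(a,a,a,a,2a+b)\sim(a,a,b,a,a)\sim(a,b,a,b,a)\sim(b,a,b,b,a).
\]
We conclude again by Lemma~\ref{lem:base}.
\end{proof}

Let $w=(p,q)$ be primitive, with $p\ge1$. A \emph{layer} is either a sequence $w^{[d]}$ or the single entry $2w$, and in the second case we set $d=4$. The \emph{order} of the layer is $dp^2$.

Surgery on the curves of a layer takes place in a tubular neighbourhood of $K_w$, and amounts to $(-1/d)$-surgery on $K_w$ relative to the torus framing. For the cable, this is the usual formula for surgery on cable knots~\cite[Section~7]{Gordon}. Equivalently, the surgery cuts along the torus and reglues by the $d$-th power of a Dehn twist along $K_w$.

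The disjoint embedding in the next lemma is that of~\cite[Lemma~4.1]{GO} and~\cite{HD2}. The description of the complement is a smooth counterpart of Symington's nodal trade~\cite{Symington}.

\begin{lemma}\label{lem:complement}
Let $\ell_1,\dots,\ell_n$ be layers of orders $o_1,\dots,o_n$, and suppose that $X=X(\ell_1,\dots,\ell_n)$ has boundary $S^1\times S^2$. Then the manifolds $X(\ell_i)$ embed disjointly in $\widehat X$, and $L_i=\de X(\ell_i)$ is a lens space with $|\pi_1(L_i)|=o_i$. Let $E$ be the complement of their interiors.
\begin{itemize}
\item[(i)] If $n=2$, then $E\cong L_1\times[0,1]$.
\item[(ii)] If $n=3$ and the $o_i$ are pairwise coprime and greater than $1$, then $E$ is the exterior of the weighted projective plane $\PP(o_1,o_2,o_3)$.
\end{itemize}
\end{lemma}

\begin{proof}
Cut $S^1\times B^3$ along level sets $H_1,\dots,H_{n-1}$ of $t$ that separate consecutive layers. These are solid tori, and they divide $X$ into copies of $X(\ell_1),\dots,X(\ell_n)$. Let $H_0,H_n\subset S^1\times S^2$ be the solid tori below the first layer and above the last one. Then
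\[
L_i=H_{i-1}\cup U_i\cup H_i,\qquad \de X=H_0\cup U_1\cup\dots\cup U_n\cup H_n,
\]
where $U_i$ is obtained from $T^2\times[0,1]$ by surgery on $\ell_i$. As noted above, $U_i$ is again a product. The meridians of $H_{i-1}$ and $H_i$ differ by the $d$-th power of a twist along a curve meeting them $p$ times. Their intersection number is therefore $\pm dp^2=\pm o_i$.

The standard $T^2$-action on $H_{i-1}$ extends freely over $U_i$, and then over $H_i$, where it is standard up to an automorphism of $T^2$. We choose these automorphisms successively, so that the actions on $L_i$ and $L_{i+1}$ agree on $H_i$. The induced action on $\de X\cong S^1\times S^2$ has the same isotropy circle at both ends, so it extends to a standard action on the cap $S^1\times B^3$.

Now shrink each $X(\ell_i)$ away from a collar of its boundary. This makes these manifolds disjoint. The complement $E$ is the union of the collars and the cap, so it carries a $T^2$-action. The orbit space is a $2n$-gon, whose sides alternate between the intervals $L_i/T^2$ and arcs of orbits with circle isotropy. All other orbits are free.

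Thus $E$ is obtained from the trivial $T^2$-bundle over a $2n$-gon by equivariantly attaching copies of $S^1\times D^2\times[0,1]$ over alternate sides. It is therefore determined by its $n$ isotropy circles (compare~\cite{OR}). For $n=2$, these are the isotropy circles of $L_1\times[0,1]$, which proves (i).

For $n=3$, let $v_1,v_2,v_3\in\Z^2$ be primitive generators of the isotropy circles, numbered so that $o_i=|\det(v_j,v_k)|$ whenever $\{i,j,k\}=\{1,2,3\}$. After changing signs, we have $\sum o_iv_i=0$. The $v_i$ generate $\Z^2$, since the $o_i$ are coprime. They therefore identify $T^2$ with the quotient of $T^3$ by the circle of weights $(o_1,o_2,o_3)$, in such a way that the isotropy circles are the images of the coordinate circles. The exterior of $\PP(o_1,o_2,o_3)=S^5/S^1$ has the same data.
\end{proof}

\section{Metrics on the balls $B_{p,q}$}\label{s:balls}

We recall the Gibbons--Hawking construction~\cite{GH}. Let $Z\subset\R^3$ be finite and nonempty, let $e\ge1$ be an integer, and let $\kappa\in\{0,1\}$. Set
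\[
V(x)=\kappa+\sum_{z\in Z}\frac{e}{2|x-z|}.
\]
There is a circle bundle over $\R^3\setminus Z$ with a connection form $\theta$, of period $2\pi$, such that $d\theta=*dV$. The metric
\begin{equation}\label{eq:GH}
V^{-1}\theta^2+V\,dx^2
\end{equation}
is hyperk\"ahler. Its completion is an orbifold with one point over each $z\in Z$. A neighbourhood of this point is the cone on the circle bundle $L(e,1)\to S^2$, so the point is smooth if $e=1$.

For $\kappa=0$ the metric is \emph{asymptotically locally Euclidean}, or ALE. For us this means that the end is identified with the end of a flat cone, in such a way that the metric on the annulus of radii $R$ and $2R$, rescaled to unit size, converges in $C^2$ to the flat one as $R\to\infty$. Cutting off the end gives a compact orbifold with boundary, which we call the \emph{truncation}.

Suppose that $\kappa=0$ and that $Z$ is invariant under the rotation $\varrho$ by $2\pi/p$ about an axis missing $Z$. Since $\R^3\setminus Z$ is simply-connected, $\varrho$ lifts to a bundle map preserving $\theta$. The lift acts on the fibres over the axis by a constant $\zeta$, which we may prescribe. Given $q$ coprime to $p$, we take the $p$-th root of unity with $\zeta^{-q}=\exp(2\pi i/p)$. The lift then generates a free isometric action of $\Z/p$. We denote the quotient by $N_{p,q}(Z,e)$. It is locally hyperk\"ahler and ALE.

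For $e=1$ these are the metrics studied by \c{S}uvaina~\cite{Suvaina}, and part (i) below is a known description of the underlying Milnor fibres. We include the argument because part (ii) relies on it.

\begin{lemma}\label{lem:ALE}
Let $w=(p,q)$ be primitive, with $p\ge1$.
\begin{itemize}
\item[(i)] If $|Z|=dp$, then $X(w^{[d]})$ is the truncation of $N_{p,q}(Z,1)$. The same holds if all $d$ framings are $+1$, rather than $-1$, relative to the tori.
\item[(ii)] If $|Z|=p$, then $X(2w)$ is obtained from the truncation of $N_{p,q}(Z,4)$ by replacing a cone neighbourhood of its singular point with a copy of $B_{2,1}$.
\end{itemize}
\end{lemma}

\begin{proof}
The circle action descends to $N=N_{p,q}(Z,e)$, with orbit space $\R^3/\varrho\cong\R^3$. The part of $N$ over a small ball centred on the axis is $(S^1\times B^3)/(\Z/p)$. The map $(\lambda,z,t)\mapsto(\lambda^p,\lambda^qz,t)$ identifies it with $S^1\times B^3$, and takes the regular orbits in the boundary to parallel copies of $K_w$. The framing of such an orbit by its neighbours is the torus framing.

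A large ball in the orbit space is a boundary connected sum of this small ball with one ball around each point of $Z/\varrho$. So the truncation of $N$ is obtained from $S^1\times B^3$ by attaching $|Z|/p$ cones on $L(e,1)$. Each cone is attached equivariantly, along a fibred solid torus, to a neighbourhood of a regular orbit. Such an attachment is determined by the sign of the Euler number, and this sign is the same for all the cones. Either sign can be arranged, since the reflection $t\mapsto-t$ of $S^1\times B^3$ is equivariant and reverses the orientation of the orbit space.

For $e=1$, each cone is a 4-ball attached along a neighbourhood of a Hopf fibre. This is a 2-handle with framing $\pm1$ relative to the neighbouring orbits, which proves (i).

For (ii), let $\nu$ be a fibred tubular neighbourhood of $K_w$ containing the cable. Write
\[
X(2w)=(S^1\times B^3)\cup_{\nu\times\{0\}}C,
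\]
where $C$ is $\nu\times[0,1]$ with the 2-handle attached along $K_{2w}\subset\nu\times\{1\}$. In the boundary of $\nu\times[0,1]\cong S^1\times B^3$, the attaching curve lies on a standard torus and has winding number $2$. Its framing is $+1$ relative to that torus. By (i), $C\cong B_{2,1}$.

Let $\mu$ and $f$ be the meridian and the orbit on $\de\nu$. The boundary of $C$ is the union of $\nu\times\{0\}$ and a solid torus with meridian $\mu-4f$. Since $f$ meets both meridians once, the circle action on $\nu$ extends to a free action on $\de C$, with Euler number $\pm4$. Replacing $C$ with the cone on $\de C$ therefore gives the truncation of $N_{p,q}(Z,4)$.
\end{proof}

We also record the usual gluing lemma, which is elementary in the $L^2$ setting.

\begin{lemma}\label{lem:glue}
Let $x$ be a point of a compact Riemannian orbifold $(O,g)$ whose link is a lens space, and let $(N,h)$ be an ALE orbifold. Form $O'$ by removing a small cone around $x$ and gluing in the truncation of $N$ by any diffeomorphism of the boundaries. Then $O'$ has a metric that agrees with $g$ outside an arbitrarily small neighbourhood of $x$, agrees with a multiple of $h$ on an arbitrarily large compact part of $N$, and has arbitrarily small $\int|\Rm|^2$ on the annulus in between.
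\end{lemma}

\begin{proof}
Diffeomorphic round lens spaces are isometric, and every diffeomorphism between them is isotopic to an isometry (see~\cite{Bonahon}; for $S^3$ this is Cerf's theorem). So we may assume that the gluing map is an isometry.

Use normal coordinates at $x$. Rescale to unit size the annulus of radii $\rho,2\rho$ around $x$ and the annulus of radii $R,2R$ in $N$. As $\rho\to0$ and $R\to\infty$, both metrics converge in $C^2$ to the same flat metric. So does their interpolation by a fixed cut-off function. The claim follows by scale invariance.
\end{proof}

\section{Metrics on small definite manifolds}\label{s:blocks}

The \emph{defect} $\delta(g)$ of a metric on a compact orbifold is the integral of $|\Rm|^2$ over the complement of the largest open set on which $g$ is locally hyperk\"ahler. It is scale-invariant. When $N$ is locally hyperk\"ahler, the gluing in Lemma~\ref{lem:glue} increases the defect by an arbitrarily small amount.

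\begin{defn}\label{def:thin}
A closed connected 4-manifold is \emph{thin} if, for every $\eps>0$, it has a metric $g$ with $\delta(g)<\eps$ that contains an isometric copy of $S^1_\eps\times B^3$.
\end{defn}

It is enough to find such metrics for all small $\eps$ with $\delta(g)=O(\eps)$. Indeed, passing to a smaller ball and rescaling lengthens the circle by any factor we like.

The flat tubes will come from the following observation.

\begin{lemma}\label{lem:tube}
Fix $\eps>0$. Suppose that the potential $V$ in \eqref{eq:GH} is sufficiently uniformly close to $1$ on a ball of radius $3/\eps$. Then the metric can be modified over a compact subset of this ball so that $\int|\Rm|^2<\eps$ on the modified region and, after rescaling, it contains $S^1_\eps\times B^3$.
\end{lemma}

\begin{proof}
Since $V$ is harmonic, $V-1$ is $C^3$-small on the concentric ball of radius $2/\eps$. In the radial gauge, \eqref{eq:GH} is then $C^2$-close to the flat product metric over that ball. Using a fixed cut-off function, we make it equal to the product metric over the ball of radius $1/\eps$.
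\end{proof}

\begin{prop}\label{prop:blocks}
The manifolds $k\CPb$ for $0\le k\le4$, and $K3$, are thin.
\end{prop}

Table~\ref{table:blocks} lists the pieces used in the proof.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Manifold & Orbifold & Pieces glued in\\
\midrule
$S^4$ & $S^4$ & none\\
$\CPb$ & $\PP((n+1)^2,(2n+1)^2,n^2)$ & three rational homology balls\\
$2\CPb$ & suspension of $L(2,1)$ & $X((1,0)^{[2]})$ and $X((1,1)^{[2]})$\\
$3\CPb$ & suspension of $L(4,1)$ & $X((1,0)^{[4]})$ and $B_{2,1}$\\
$4\CPb$ & $\PP((n+1)^2,(2n+1)^2,n^2)$ & two rational homology balls, $X(w^{[4]})$\\
$K3$ & $T^4/\pm1$ & sixteen copies of $T^*S^2$\\
\bottomrule
\end{tabular}
\medskip
\caption{The building blocks.}\label{table:blocks}
\end{table}

\begin{proof}
Fix $\eps>0$.

\smallskip
\emph{The cases $k=1,4$.} Consider the triple \eqref{eq:branch}. For $k=4$, replace its entry $2w$ by $w^{[4]}$. In both cases the three layers have orders $(n+1)^2$, $(2n+1)^2$ and $n^2$, which are pairwise coprime. By Proposition~\ref{prop:slides} and Lemma~\ref{lem:complement}, $k\CPb$ is the union of the three manifolds $X(\ell_i)$ and the exterior of
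\[
P_n=\PP\bigl((n+1)^2,(2n+1)^2,n^2\bigr).
\]

Give $P_n$ the quotient metric from the round $S^5$. After division by $(2n+1)^2$, the weights lie in $[1/9,1]$. The corresponding Killing fields form a compact family of nowhere vanishing vector fields on $S^5$. By O'Neill's formula, the curvature of $P_n$ is therefore bounded independently of $n$. The principal orbits have length at least $2\pi n^2$, so $P_n$ has volume $O(n^{-2})$. Hence
\[
\int_{P_n}|\Rm|^2=O(n^{-2}).
\]

By Lemmas~\ref{lem:ALE} and~\ref{lem:glue}, we can glue in the three pieces $X(\ell_i)$ with an arbitrarily small increase in defect. For $k=1$, the piece $X(2w)$ takes two steps. We first glue in the orbifold $N_{p,q}(Z,4)$, where $w=(p,q)$, and then glue the ALE metric on $B_{2,1}$ into its singular point. This gives metrics on $k\CPb$ with defect $O(n^{-2})$.

We find the tube in the middle piece $B_{p,4}$, where now $p=2n+1$. Here $e=1$, and $Z=\{z_1,\dots,z_p\}$ is a regular polygon, with side length $l$ say. Let $y$ be the midpoint of the side $z_pz_1$, and choose the size of the polygon so that $V(y)=1$. Since $|y-z_j|\le jl$, we have
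\[
1=V(y)\ge\sum_{j=1}^p\frac1{2jl},\qquad\text{so}\qquad l\ge\tfrac12\log p .
\]
The ball of radius $l/4$ around $y$ misses $Z$. It is also disjoint from its images under the nontrivial powers of $\varrho$, so the region over it embeds in $N_{p,4}(Z,1)$. On this ball $V$ is positive and harmonic. By Harnack's inequality, $V\to1$ uniformly on the ball of radius $3/\eps$ around $y$ as $n\to\infty$. For large $n$, Lemma~\ref{lem:tube} gives the tube, and Lemma~\ref{lem:glue} allows us to keep it intact during the gluing.

\smallskip
\emph{The cases $k=0,2,3$.} Let $e=1,2,4$ respectively, and consider \eqref{eq:GH} with $Z=\{0\}$ and $\kappa=1$. This is a quotient of the Taub--NUT metric by $\Z/e$. Writing $\rho=|x|$, it reads
\[
V^{-1}\theta^2+V\,(d\rho^2+\rho^2g_{S^2}),\qquad V=1+\frac e{2\rho},
\]
where $\theta$ is pulled back from the homogeneous connection on $L(e,1)\to S^2$.

Fix a cut-off function $\psi$ on $[1,2]$, equal to $1$ near $1$ and to $0$ near $2$. Fix also a positive function $\varphi$ on $[1,2]$, equal to the identity near $1$ and constant near $2$. On the region $R\le\rho\le2R$, replace $V$ by $1+\psi(\rho/R)e/(2\rho)$, and replace $\rho^2g_{S^2}$ by $R^2\varphi(\rho/R)^2g_{S^2}$. The new metric is a product near $\rho=2R$, so we can double it there. The double is an orbifold with exterior $L(e,1)\times[0,1]$ when $e>1$, and it is $S^4$ when $e=1$.

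The modified region is a Riemannian circle bundle over a 3-manifold with curvature $O(R^{-2})$. The first two derivatives of the fibre length, as well as $d\theta$ and its covariant derivative, are also $O(R^{-2})$. So this region has curvature $O(R^{-2})$ and volume $O(R^3)$, and the double has defect $O(R^{-1})$. Since $V\to1$ at infinity, Lemma~\ref{lem:tube} provides a tube in the region $\rho<R$ when $R$ is large. This settles $k=0$.

By Proposition~\ref{prop:slides}(iii) and Lemma~\ref{lem:complement}(i), $2\CPb$ and $3\CPb$ are obtained from $L\times[0,1]$ by gluing in two manifolds of the form $X(w^{[d]})$. Here $L$ is a lens space of order $2$ or $4$ respectively, so it is diffeomorphic to $L(e,1)$. We conclude by Lemmas~\ref{lem:ALE}(i) and~\ref{lem:glue}.

\smallskip
\emph{The case of $K3$.} This is the Kummer construction. If $T^3$ is a large flat torus, the smooth part of the flat orbifold $(S^1_\eps\times T^3)/\pm1$ contains $S^1_\eps\times B^3$. We glue the Eguchi--Hanson metric on $T^*S^2$, which is hyperk\"ahler and ALE, into each of its sixteen singular points.
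\end{proof}

\begin{rmk}
The case $k=4$ can also be deduced from LeBrun's resolution of $(S^1\times S^3)/(\Z/2)$ in~\cite{LeBrunOptimal}. If one only wants $\int|r|^2$ to be small on $\CPb$, one can instead replace one half of the double for $e=1$ by Page's Taub-bolt metric~\cite{Page}. That metric is not locally hyperk\"ahler, so it cannot be used for Theorem~\ref{thm:main}.
\end{rmk}

\section{Sums along short circles}\label{s:sums}

A connected sum lowers $2\chi+3\tau$ by $4$, so it cannot preserve thinness in general. Summing along circles instead makes both $\chi$ and $\tau$ additive.

\begin{prop}\label{prop:sum}
Let $M_1$ and $M_2$ be thin oriented manifolds, and let $F$ be either $S^2\times S^2$ or $\CP\#\CPb$. Then $M_1\#M_2\#F$ is thin.
\end{prop}

\begin{proof}
We first trade the given tubes for tubes around trivial loops, whose framings we can choose. Fix a framed unknot in the interior of $B^3$. We claim that, for small $\eta$, there are metrics $h_\eta$ on $B^3$ such that:
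\begin{itemize}
\item $h_\eta$ is Euclidean near $\de B^3$;
\item the curvature and volume of $h_\eta$ are bounded independently of $\eta$;
\item a tubular neighbourhood of the unknot is isometric to $S^1_\eta\times D^2$, compatibly with the framing.
\end{itemize}
To construct them, fix a metric on the exterior of the unknot that is Euclidean near $\de B^3$ and equal to $dt^2+d\alpha^2+d\beta^2$ near the boundary torus. Here $\alpha$ and $\beta$ are angular coordinates along the framing curve and the meridian. Attach a cylinder with the metric $dt^2+f(t)^2d\alpha^2+d\beta^2$, where $f$ decreases from $1$ to $\eta$. We take $\log f$ constant near both ends, of slope $-1$ outside two intervals of length $1$, and with uniformly bounded first and second derivatives. Finally, attach the product of $S^1_\eta$ with a fixed disc that has a cylindrical end and contains a flat unit disc. This proves the claim.

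Now take metrics on $M_1$ and $M_2$ as in Definition~\ref{def:thin}, with $\eps$ small, and set $\eta=\eps^2$. In each $M_i$, replace $S^1_\eps\times B^3$ by $S^1_\eps\times(B^3,h_\eta)$. This adds $O(\eps)$ to the defect. The new metric contains $S^1_\eta\times(S^1_\eps\times D^2)$, and hence two disjoint copies of $S^1_\eta\times\eps B^3$.

In the first copy in each $M_i$, we take the connected sum of the two balls $\eps B^3$, using a fixed metric scaled by $\eps$, and multiply by $S^1_\eta$. We do so compatibly with the orientations of $M_1$ and $M_2$. The neck has curvature $O(\eps^{-2})$ and volume $O(\eta\eps^3)$, so it adds $O(\eta/\eps)=O(\eps)$ to the defect. The second copy is untouched, and it rescales to $S^1_\eps\times B^3$. The resulting manifold $M$ is therefore thin.

It remains to identify $M$. The loop along which we summed lies in a 4-ball in $M_i$, so the complement of its neighbourhood is $M_i\#(D^2\times S^2)$. The two complements are glued by a map of $S^1\times S^2$ that is orthogonal on each sphere. Thus $M=M_1\#M_2\#F'$ for some $S^2$-bundle $F'$ over $S^2$. Changing the framing of one of the two unknots by $1$ changes the gluing map by the generator of $\pi_1(SO(3))$. So both bundles occur.
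\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\int|\ro|^2\le\int|r|^2\le6\,\delta(g)$, the `if' direction follows from \eqref{eq:HT}, applied with both orientations.

For the converse, orient $M$ so that $\tau\le0$. We show that $M$ is thin. If $M=j\CP\#k\CPb$, then $k\ge j$ and
\[
2\chi+3\tau=4(j+1)-(k-j)\ge0 .
\]
So we can write $k-j=k_0+\dots+k_j$ with $0\le k_i\le4$. Each $k_i\CPb$ is thin by Proposition~\ref{prop:blocks}. Applying Proposition~\ref{prop:sum} a total of $j$ times, with $F=\CP\#\CPb$, we find that
\[
k_0\CPb\#\dots\#k_j\CPb\#j(\CP\#\CPb)=M
\]
is thin.

If $M=nK3\#m(S^2\times S^2)$, then
\[
2\chi+3\tau=4(m+1-n)\ge0.
\]
We apply Proposition~\ref{prop:sum} a total of $m$ times, with $F=S^2\times S^2$, to $n$ copies of $K3$ and $m+1-n$ copies of $S^4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
Orient $M$ so that $\tau\le0$, and set $c=2\chi+3\tau$. By \eqref{eq:HT}, every metric satisfies
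\[
\int|r|^2\ge\int|\ro|^2\ge8\pi^2\max\{0,-c\}.
\]
In view of \eqref{eq:GB}, both formulas follow once we show that $\int|r|^2$ can be made arbitrarily close to the right-hand side. For $c\ge0$, this follows from Theorem~\ref{thm:main}.

Suppose that $c<0$. By \eqref{eq:HT},
\[
\int|r|^2=-8\pi^2c+Q(g),\qquad\text{where}\qquad Q(g)=\int\Bigl(\frac{s^2}3+4|W^+|^2\Bigr),
\]
so we need to show that $\inf Q=0$. We can write $M$ as a connected sum of $M_0$ with copies of $\CPb$ or with copies of $K3$, where respectively
\[
M_0=j\CP\#(5j+4)\CPb\qquad\text{or}\qquad M_0=(m+1)K3\#m(S^2\times S^2).
\]
Both $M_0$ and $K3$ have $2\chi+3\tau=0$, so they have $\inf Q=0$ by Theorem~\ref{thm:main}.

The rest of the argument is as in~\cite{LeBrunOptimal}. The Burns metric on the complement of a point in $\CPb$ is asymptotically Euclidean and has $s=0$ and $W^+=0$. By Lemma~\ref{lem:glue}, the condition $\inf Q=0$ is therefore preserved by summing with $\CPb$. Similarly, the metric $(1+|x|^{-2})^2dx^2$ on $\R^4\setminus\{0\}$ is scalar-flat and conformally flat, and has two asymptotically Euclidean ends. Gluing at each end as in Lemma~\ref{lem:glue} shows that the condition $\inf Q=0$ is preserved by connected sums. Hence it holds for $M$.
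\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:optimal}]
In case (i), $\I_\Rm(M)=8\pi^2\chi$. By \eqref{eq:GB}, this value is attained exactly when $\ro=0$.

In case (ii), orient $M$ so that $\tau\le0$. By Corollary~\ref{cor:values}, \eqref{eq:GB} and \eqref{eq:HT}, a metric is optimal exactly when $s=0$ and $W^+=0$. By~\cite{LM}, each manifold in the statement carries such a metric, and every closed simply-connected 4-manifold that carries one is homeomorphic to a manifold in that list. Finally, a standard manifold is determined by its intersection form.
\end{proof}

Our metrics involve several very different scales, and we have no pointwise control on their Ricci curvature. The following question is not answered by our construction.

\begin{quest}
Does every standard 4-manifold with $2\chi\ge3|\tau|$ admit metrics with $|r|\le1$ and arbitrarily small volume? In particular, do $2\CP$ and $3\CP$?
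\end{quest}

\end{document}
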